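\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Kmax}{K_{\max}}
\newcommand{\Kmin}{K_{\min}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\vph}{\varphi}
\newcommand{\heat}{(\partial_t-\Delta)}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Vol}{Vol}

\title{\bf Mollification of pointwise pinched negative curvature using Ricci flow, and the Gromov--Thurston manifolds}
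\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider complete non-flat manifolds of dimension at least three whose sectional curvatures are nonpositive and pinched at each point separately, with no relation assumed between different points. By running a local Ricci flow for a time that depends on the point, we find a nearby metric in the bi-Lipschitz sense, almost as well pinched, whose scalar curvature is negative and controls all derivatives of the curvature tensor. After multiplication by minus its scalar curvature, this metric has bounded geometry and is Gromov hyperbolic on the universal cover. The constants depend only on the dimension and the pinching.

One consequence is that in each dimension $n\geq4$, and for each $\de>0$, there is a closed negatively curved manifold with no pointwise $\de$-pinched metric. This is the pointwise version of the theorem of Gromov and Thurston. We also show that pointwise pinching close to $1$ can be converted into global pinching close to $1$, and that a pointwise pinched Cartan--Hadamard manifold is either flat or has many bounded harmonic functions. The flow is constructed by the extension method of Hochard and Simon--Topping.
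\end{abstract}

\tableofcontents

\section{Introduction}

A pinching hypothesis can compare all the sectional curvatures of a manifold with each other, or only those at the same point. In positive curvature, Ricci flow has shown that the second, weaker, hypothesis is often enough; see for example \cite{BS,DLSST}. Much less is known in negative curvature. The basic tools there, such as the Margulis lemma and the thinness of triangles, refer to a fixed length scale, and a pointwise hypothesis does not supply one. In this paper we use Ricci flow as a local mollifier, following Simon and Topping \cite{ST}, in order to find a substitute for that scale.

Let $\Kmin$ and $\Kmax$ denote the smallest and largest sectional curvatures at a point. For $\de\in(0,1)$, we call a curvature tensor \emph{$\de$-pinched} if
$$\Kmax\leq\de\Kmin.$$
This forces all its sectional curvatures to be nonpositive. A metric is \emph{pointwise $\de$-pinched} if its curvature tensor is $\de$-pinched at each point. It is \emph{globally $\de$-pinched} if, after scaling, all its sectional curvatures lie in $[-1,-\de]$.

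Gromov and Thurston \cite{GT} proved that for each $n\geq4$ and $\de>0$ there is a closed negatively curved $n$-manifold with no globally $\de$-pinched metric. The problem we settle is whether this remains true for pointwise pinching. For $\de\geq1/4$ there are obstructions coming from harmonic maps, due to Hern\'andez \cite{Her}, Yau--Zheng \cite{YZ} and Gromov \cite{Gr91}. To our knowledge, for $\de<1/4$ no closed negatively curved manifold was known that fails to carry a pointwise $\de$-pinched metric.

The solution rests on the following theorem, which assumes no bound on the size of the curvature and no noncollapsing.

\begin{thm}[Mollification theorem]\label{moll}
Suppose $n\geq3$ and $0<\ep<\de<1$, and let $(M^n,g_0)$ be complete, non-flat and pointwise $\de$-pinched. Then there exist a smooth metric $g$ on $M$ and a function $\rho:M\to(0,\infty)$, $1$-Lipschitz with respect to $g_0$, such that $g$ is pointwise $(\de-\ep)$-pinched and
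\begin{equation}\label{moll_est}
\left\{
\begin{aligned}
&(1+\ep)^{-1}g_0\leq g\leq(1+\ep)g_0\\
&\Kmax(g)\leq-c\rho^{-2}\\
&|\nabla^j\Rm|_g\leq C_j\rho^{-2-j}\qquad\text{for all }j\geq0.
\end{aligned}
\right.
\end{equation}
The positive constants $c$ and $C_j$ depend only on $n$, $\de$, $\ep$ and, for $C_j$, on $j$.
\end{thm}

\begin{rmk}
The function $\rho$ has to be allowed to vary. Let $h$ be a hyperbolic metric on a closed manifold of large diameter, and let $f$ have small first and second derivatives but large oscillation. Then $e^{2f}h$ is pointwise pinched with constant close to $1$, while its curvature takes values of very different sizes. The restriction $n\geq3$ is also needed, since in two dimensions the hypothesis just says that the curvature is nonpositive.
\end{rmk}

The example suggests removing the variation of $\rho$ by a conformal change.

\begin{thm}[Pointwise pinched manifolds are uniformly hyperbolic after a conformal change]\label{hyp}
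In the setting of Theorem \ref{moll}, the metric
$$\hat g:=\frac{-\Scal_g}{n(n-1)}\,g$$
is complete and satisfies $|\nabla^j\Rm|_{\hat g}\leq C_j$ for all $j\geq0$. Its universal cover has injectivity radius at least $c>0$ and is $\Delta_0$-hyperbolic in the sense of Gromov. The constants $c$, $C_j$ and $\Delta_0$ have the same dependencies as in Theorem \ref{moll}.
\end{thm}

Conformal changes by a regularity scale are known to produce hyperbolic spaces in other settings, notably quasihyperbolic metrics on uniform domains \cite{BHK} and Lohkamp's unfoldings of minimal hypersurfaces \cite{Loh}. Theorem \ref{hyp} gives the answer to our problem.

\begin{cor}[Gromov--Thurston theorem for pointwise pinching]\label{GTcor}
For every $n\geq4$ and every $\de\in(0,1)$, there is a closed $n$-manifold that admits a metric of negative sectional curvature, but no pointwise $\de$-pinched metric.
\end{cor}

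The manifolds are the branched covers of \cite{GT}. We prove the corollary in Section \ref{GT_sect}.

Theorem \ref{hyp} does not assert that $\hat g$ has negative curvature, and we do not know whether pointwise $\de$-pinching always yields a globally $\de'(n,\de)$-pinched metric. We can prove this when $\de$ is close to $1$.

\begin{thm}[From pointwise to global pinching near constant curvature]\label{near1}
For all $n\geq3$ and $\ep>0$ there exists $\de<1$ such that every complete, non-flat, pointwise $\de$-pinched $(M^n,g_0)$ carries a complete metric with all sectional curvatures in $[-1-\ep,-1+\ep]$. This metric is conformal to one that is $(1+\ep)$-bi-Lipschitz to $g_0$.
\end{thm}

This is a stability statement for Schur's theorem. It differs from the integral estimates of Nikolaev \cite{Nik} and De Lellis--Topping \cite{DT} in requiring no further control on the geometry. It also shows that Gromov's theorem on almost hyperbolic manifolds of bounded volume \cite{Gr78} holds under pointwise pinching, with simplicial volume in place of volume.

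Pointwise pinching also occurs in the study of the Dirichlet problem at infinity. There it is combined with a positive bottom of the spectrum, by Cheng \cite{Cheng}, or with an upper curvature bound $-c/r^2$, by V\"ah\"akangas \cite{Va}. For the existence of bounded harmonic functions, no second hypothesis is needed.

\begin{cor}\label{harm}
Suppose $(M^n,g_0)$ is complete, simply connected and pointwise $\de$-pinched, for some $n\geq3$ and $\de\in(0,1)$. Then either it is flat, or its space of bounded harmonic functions is infinite dimensional.
\end{cor}

To state the existence theorem behind these results, we need to identify the correct length scale. Let $(M,g_0)$ be as in Theorem \ref{moll} and let $X$ be its universal cover. Distances $d$ and balls $B(x,r)$ refer to $g_0$ and are taken in $X$ unless we say otherwise. Define the measure $\mu:=-\Scal_{g_0}\,dV_{g_0}$ and set
$$\Theta(x,r):=r^{2-n}\mu(B(x,r)),\qquad F(x,R):=\max\{\Theta(y,s):d(x,y)+2s\leq R\},$$
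with $\Theta(y,0):=0$. The function $F$ is continuous and nondecreasing in $R$. It tends to infinity with $R$, by Lemma \ref{mono} below. For $m>0$ define
$$\rho_m(x):=\max\{R:F(x,R)\leq m\}\in(0,\infty).$$
Then $\rho_m$ is $1$-Lipschitz and descends to $M$, and $F(x,\rho_m(x))=m$. Throughout the paper we write $\ga:=\de/3$.

\begin{thm}[Local existence theorem]\label{exist}
For $n\geq3$ and $\de\in(0,1)$ there exist $m_1,T,\eta>0$ such that the following holds. If $(M^n,g_0)$ is complete, non-flat and pointwise $\de$-pinched, and $\rho_1:=\rho_{m_1}$, then there is a smooth Ricci flow $g(t)$ on the region
$$\{(x,t)\in M\times[0,\infty):t<T\rho_1(x)^2\}$$
with $g(0)=g_0$ and, for $t>0$,
\begin{equation}\label{exist_est}
|\Rm|(x,t)\leq\frac{\eta}{t}\left(\frac{t}{T\rho_1(x)^2}\right)^{\ga}.
\end{equation}
\end{thm}

The proof follows the method of Hochard \cite{Ho16} and Simon--Topping \cite{ST}. One repeatedly completes the metric near the edge of its domain, restarts the flow, and recovers the original curvature bound on a smaller domain. We use the form of the restarting step given by Lee and Topping \cite{LT}, which allows collapsing. Ricci flows under other smallness conditions of Morrey type have been constructed by Chan--Lee \cite{CL} and Chau--Martens \cite{CM}.

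The main difficulty is the \emph{lower} bound for the size of the curvature in \eqref{moll_est}. A local flow preserves pinching only up to an error that enters from the edge of its domain. We must exclude the possibility that the curvature is so small that this error dominates. We do so in Section \ref{doub_sect}, by proving that $\mu$ is a doubling measure up to the scale $\rho_m$. There the flow is used to linearise the problem, and the linear problem is solved with the second Bianchi identity.

\emph{Conventions:} Manifolds are connected and $n\geq3$. We write $u:=-\Scal$. Positive constants $c$ and $C$ depend only on $n$, $\de$ and any orders of differentiation or decay that appear, unless indicated otherwise.

\section{Monotonicity and Liouville lemmata}

Let $G:=\Ric-\frac12\Scal\,g$ be the Einstein tensor of a $\de$-pinched curvature tensor, and let $v$ be a unit vector. Then $G(v,v)$ is minus the sum of the sectional curvatures of the coordinate planes in $v^\perp$. Also $\Ric(v,v)\leq-\de u/n$. Hence
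\begin{equation}\label{alg}
|\Rm|\leq Cu,\qquad cu\leq G(v,v)\leq\Big(\frac12-\frac\de n\Big)u,\qquad\tr G=\frac{n-2}2\,u.
\end{equation}
The first lemma is the usual monotonicity argument for a divergence-free tensor, as in Price \cite{Pr}.

\begin{lemma}[The monotonicity lemma]\label{mono}
For $x\in X$ and $0<r\leq R$ we have $\Theta(x,r)\leq(r/R)^{2\ga}\Theta(x,R)$.
\end{lemma}

\begin{proof}
Write $f(r):=\mu(B(x,r))$. In a Cartan--Hadamard manifold, $\Hess\frac12d(x,\cdot)^2\geq g_0$. Since $G\geq0$ is divergence free, \eqref{alg} gives
$$\Big(\frac12-\frac\de n\Big)rf'(r)\geq r\int_{\partial B(x,r)}G(\partial_r,\partial_r)\geq\int_{B(x,r)}\tr G=\frac{n-2}2f(r).$$
Therefore $rf'\geq(n-2)(1+2\de/n)f\geq(n-2+2\ga)f$.
\end{proof}

Summing over dyadic annuli, we deduce that for all $a,t>0$,
\begin{equation}\label{gauss_mono}
t^{-n/2}\int_{B(x,R)}e^{-d(x,z)^2/(at)}\,d\mu(z)\leq C(a)\,\Theta(x,R)R^{-2\ga}t^{\ga-1}.
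\end{equation}

The second lemma concerns the linearised problem. By a \emph{linearised $\de$-pinched curvature} on an open set $\Omega\subset\R^n$ we mean a Radon measure $W$, with values in the algebraic curvature tensors, such that
\begin{itemize}
\item $W$ satisfies the Euclidean second Bianchi identity in the sense of distributions, and
\item $\int\vph\,dW$ is $\de$-pinched for every continuous $\vph\geq0$ of compact support.
\end{itemize}
The $\de$-pinched tensors form a closed convex cone, so these conditions are preserved by convolution with a nonnegative kernel. We write $\nu:=-\Scal(W)\geq0$.

\begin{lemma}[The Liouville lemma]\label{liou}
Let $W$ be a linearised $\de$-pinched curvature on a connected open set $\Omega$. Then $W=0$ in each of the following cases.
\begin{enumerate}
\item[(a)] The measure $\nu$ vanishes on some ball.
\item[(b)] We have $\Omega=\{x_n>0\}$ and $\nu(B(x,x_n/2))\leq x_n^{n-2}$ for all $x\in\Omega$.
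\end{enumerate}
\end{lemma}

Part (a) is a simple case of the doubling property of adjoint solutions of nondivergence equations, cf.\ Bauman \cite{Ba}. For related qualitative results on the sign of pointwise pinched curvature, see Gao--Liu--Zhang \cite{GLZ}.

\begin{proof}
(a) Suppose that $\nu$ vanishes on $B(0,b)$, and that $a>b$ with $\overline{B(0,a)}\subset\Omega$. The Einstein tensor $G$ of $W$ is divergence free. Test it against the Hessian of $\psi:=(a^2-|x|^2)_+^p$, where $p\geq3$. By \eqref{alg},
$$0=\int\langle G,\Hess\psi\rangle\geq2p\int(a^2-|x|^2)_+^{p-2}\big(c(p-1)|x|^2-Ca^2\big)\,d\nu.$$
For large $p$ the integrand is positive on $\{b\leq|x|<a\}$, so $\nu$ vanishes on $B(0,a)$. A chain of such balls reaches every point of $\Omega$.

(b) Suppose $W\neq0$. Convolve with a kernel of small radius $h_0/4$. We obtain a smooth solution on $\{x_n\geq h_0\}$, still called $W$, with $\nu=u\,dx$. It is bounded, together with its derivatives, on each horizontal slab, and
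\begin{equation}\label{whitney}
\int_{B(x,x_n/4)}u\leq x_n^{n-2}.
\end{equation}
By taking $h_0$ small and translating horizontally, we may assume that $u(h_1e_n)>0$ for some $h_1>h_0$.

Write $x=(p,z)\in\R^2\times\R^{n-2}$. Let $q$ be minus the sectional curvature of $W$ in the plane $e_1\wedge e_2$, so that $cu\leq q\leq Cu$. Define
$$\Phi_R(z):=\int_{\R^2}q(p,z)e^{-|p|/R}\,dp.$$
By the Bianchi identity, each $z$-derivative of $W_{1212}$ is a sum of $p$-derivatives of components of $W$. Integrating by parts, we find that
\begin{equation}\label{Phi}
|\nabla_z\Phi_R|\leq\frac CR\Phi_R.
\end{equation}
For large $R$, cover $\R^2\times\{|z-Re_n|<R/8\}$ by balls of radius $R/4$ centred on a lattice at height $R$. Then \eqref{whitney} shows that the average of $\Phi_R$ over $\{|z-Re_n|<R/8\}$ is at most $C$. By \eqref{Phi}, for each fixed $z$ we have $\Phi_R(z)\leq C$ once $R$ is large. Letting $R\to\infty$ gives
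\begin{equation}\label{planes}
\int_{\R^2}u(p,z)\,dp\leq C\qquad\text{for every }z.
\end{equation}

Let $\Pi$ be the three-dimensional half-space $\{(p,he_n):h\geq h_0\}$, and write $\langle x\rangle:=(1+|x|^2)^{1/2}$. For $h\geq\max(1,h_1)$, \eqref{Phi} gives $\Phi_h(he_n)\geq c\,\Phi_1(h_1e_n)>0$. At height $h\geq1$ we also have $h^{-1}e^{-|p|/h}\leq C\langle x\rangle^{-1}$. Integrating in $h$, we conclude that
\begin{equation}\label{diverges}
\int_\Pi\frac{u}{\langle x\rangle}=\infty.
\end{equation}

On the other hand, the restriction of $W$ to $\Pi$ is a three-dimensional $\de$-pinched curvature tensor satisfying the Bianchi identity. Its Einstein tensor $G^\Pi$ is therefore divergence free, with eigenvalues between $cu$ and $Cu$. On $\Pi$, the function $\langle x\rangle$ is convex, with gradient at most $1$ and Laplacian at least $2/\langle x\rangle$. Apply the divergence theorem to $G^\Pi(\nabla\langle x\rangle,\cdot)$ on a slab $h_0\leq h\leq H$. By \eqref{planes}, $u$ is integrable on the slab, so the lateral boundary terms vanish along a sequence of radii. The terms from the two faces are at most $C$. Thus the integral of $u/\langle x\rangle$ over the slab is bounded independently of $H$, contradicting \eqref{diverges}.
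\end{proof}

\section{Local curvature estimates}

We say that a Ricci flow on $U\times[0,\tau]$, with $g(0)=g_0$ on $U$, is \emph{$A$-controlled up to time $\tau$} if
$$|\Rm|\leq k(t):=A\tau^{-\ga}t^{\ga-1}\qquad\text{on }U\times(0,\tau].$$
This property is scale invariant, and it persists if $\tau$ is reduced. We have $tk(t)\leq A$ and $\int_0^\tau k=A/\ga$. Set
$$\de(t):=\de-C_0\int_0^tk,$$
where $C_0=C_0(n)$ is the constant that will appear in \eqref{ell_ev}. Fix $A_0=A_0(n,\de)\leq\ga$ so small that, whenever $A\leq A_0$, we have $\de(t)\geq\de/2$ and the lengths of curves change by a factor of at most $2$ along the flow.

We will use the following case of the local maximum principle of Lee and Tam.

\begin{lemma}[{\cite[Theorem 1.1]{LeeTam}}]\label{lmp}
Let $(N^n,g(t))$, $t\in[0,\tau]$, be a possibly incomplete Ricci flow with $\Ric\leq a/t$. Suppose $\vph$ is continuous, $\vph\leq a/t$, and $\heat\vph\leq0$ in the barrier sense wherever $\vph>0$. If $B_{g(0)}(y,2)\subset\subset N$ and $\vph(\cdot,0)\leq0$ on this ball, then for each $l>a+1$ there is $T_1=T_1(n,a,l)>0$ such that $\vph(y,t)\leq t^l$ for $t\leq\min(\tau,T_1)$.
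\end{lemma}

\begin{lemma}[Subsolution estimate]\label{sub}
Suppose that a Ricci flow on $B(x,5)\subset X$ is $A$-controlled up to time $\tau\leq1$, where $A\leq A_0$. Suppose $v\geq0$ is continuous on $B(x,5)\times[0,\tau]$, and that for some constant $b$ and all $t>0$ we have $v\leq bk(t)$, and $\heat v\leq bk(t)v$ in the barrier sense wherever $v>0$. Then for $y\in B(x,1)$, $t\in(0,\tau]$ and $l\in\N$,
$$v(y,t)\leq Ct^{-n/2}\int_{B(x,4)}e^{-d(y,z)^2/(Ct)}v(z,0)\,dV_{g_0}(z)+C_lAt^l,$$
where the constants may also depend on $b$.
\end{lemma}

\begin{proof}
Let $P_{s,t}$ be the solution operator of $\heat w=0$ on $B(x,4)$ with zero boundary values, and let $H(y,t;z,s)$ be its kernel. We first recall why
\begin{equation}\label{kernel}
H(y,t;z,0)\leq Ct^{-n/2}e^{-d(y,z)^2/(Ct)},
\end{equation}
following Davies \cite{Dav}. The Euclidean Sobolev inequality holds on $X$ with a dimensional constant \cite{HS}. It therefore holds for each $g(t)$, for functions supported in $B(x,4)$. The logarithmic time derivative of the volume form, and the potential in the adjoint equation, are bounded by $Ck(t)$. They contribute only a factor $\exp(C\int k)\leq C$ to energy estimates.

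Let $f$ be a function with $|\nabla f|_{g_0}\leq\lambda$. For a solution $w$ we have $\frac d{dt}\int e^{2f}w^2\leq C(\lambda^2+k)\int e^{2f}w^2$. Together with Moser's mean value inequality at scale $\sqrt t$, this gives
$$\|e^fP_{t/2,t}e^{-f}\|_{L^2\to L^\infty}\leq Ct^{-n/4}e^{C\lambda^2t}.$$
The same argument for the adjoint equation gives the same bound for $\|e^fP_{0,t/2}e^{-f}\|_{L^1\to L^2}$. Compose the two, take $f=\lambda\,d(z,\cdot)$, and optimise in $\lambda$ to obtain \eqref{kernel}.

Now let $0\leq\chi\leq1$ be a cutoff function supported in $B(x,4)$ and equal to $1$ on $B(x,3)$. Apply Lemma \ref{lmp} on $B(x,4)$ to
$$\vph:=(bA)^{-1}\Big(e^{-b\int_0^tk}\,v-P_{0,t}\big(\chi v(\cdot,0)\big)\Big)\leq1/t.$$
This gives $\vph(y,t)\leq C_lt^l$ for $t\leq T_1$. For $t\geq T_1$ the same bound follows from $\vph\leq1/t$. We conclude using \eqref{kernel}.
\end{proof}

Lemma \ref{sub} applies to $v=|\Rm|$. It also controls the loss of pinching.

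\begin{lemma}[Persistence of pinching]\label{pers}
For a flow as in Lemma \ref{sub}, and each $l\in\N$, we have
$$\Kmax\leq\de(t)\Kmin+C_lt^l\qquad\text{on }B(x,1)\times[0,\tau].$$
\end{lemma}

\begin{proof}
Let $\ell:=(\Kmax-\de(t)\Kmin)_+$, which vanishes at $t=0$. We claim that every sectional curvature $K$ satisfies
\begin{equation}\label{Kbound}
|K|\leq-\Kmin+\frac{2\ell}{1-\de}.
\end{equation}
If $\Kmin\leq0$, this holds because $\Kmax\leq\ell$. If $\Kmin>0$, it holds because $(1-\de)\Kmax\leq\ell$.

At a point where $\ell>0$, choose planes that realise $\Kmax$ and $\Kmin$, and extend them by parallel transport using Uhlenbeck's trick. The evolution equation of the curvature tensor gives, in the barrier sense,
\begin{equation}\label{ell_ev}
\heat\ell\leq-\de'(t)\Kmin+C_0k(t)\max|K|
\end{equation}
for some $C_0=C_0(n)$. Since $\de'(t)=-C_0k(t)$, \eqref{Kbound} shows that the right-hand side is at most $2C_0k\ell/(1-\de)$. Now apply Lemma \ref{sub}.
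\end{proof}

\section{Proof of the Local Existence Theorem \ref{exist}}

The flow will be restarted using the following combination of Hochard's conformal completion \cite{Ho19} with Shi's existence theorem.

\begin{lemma}[{\cite[Proposition 4.2]{LT}}]\label{restart}
There exist $\alpha=\alpha(n)>0$ and $\Lambda=\Lambda(n)>1$ with the following property. If $(N^n,h_0)$ is a possibly incomplete manifold with $|\Rm|\leq\lambda^{-2}$, then there is a smooth Ricci flow $h(t)$ on $N$, for $t\in[0,\alpha\lambda^2]$, with $|\Rm|\leq\Lambda\lambda^{-2}$ and with $h(0)=h_0$ on $\{x:B_{h_0}(x,\lambda)\subset\subset N\}$.
\end{lemma}

The next lemma is our analogue of \cite[Lemma 4.4]{ST}. Restarting the flow costs a fixed factor in the curvature bound, and Lemmata \ref{mono} and \ref{sub} win that factor back.

\begin{lemma}[Extension Lemma]\label{ext}
There exist $\eta\in(0,A_0]$, $m_1>0$ and $L\geq10$, depending only on $n$ and $\de$, such that the following holds. Let $\sigma:M\to[0,\infty)$ be $1$-Lipschitz with $\sigma\leq\rho_{m_1}$. Suppose that a Ricci flow on $\{\sigma>L\sqrt\tau\}$ is $\eta$-controlled up to time $\tau$. Then its restriction to $\{\sigma>2L\sqrt\tau\}$ extends to a smooth Ricci flow that is $\eta$-controlled up to time $4\tau$.
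\end{lemma}

\begin{proof}
Set $\eta:=\min\{\alpha/3,A_0/(4\Lambda)\}$ and $L:=10L_1+3\eta^{-1/2}$, with $L_1\geq1$ to be chosen. Apply Lemma \ref{restart} to $g(\tau)$ with $\lambda:=\sqrt{\tau/\eta}$, noting that $\alpha\lambda^2\geq3\tau$. Lengths for $g(\tau)$ and $g_0$ agree up to a factor of $2$, so the metric is unchanged on
$$U:=\{\sigma>L\sqrt\tau+3\lambda\}.$$
We therefore obtain a smooth extension of the flow on $U$, with $|\Rm|\leq\Lambda\eta/\tau$ for $t\in[\tau,4\tau]$. The extended flow is $4\Lambda\eta$-controlled up to time $4\tau$.

Lift the flow to $X$. Let $\sigma(x)>2L\sqrt\tau$ and set $r:=L_1\sqrt{4\tau}$. Then $B(x,5r)$ lies in the lift of $U$. Also $8r\leq\rho_{m_1}(x)$, so $\Theta(x,4r)\leq m_1$. Apply Lemma \ref{sub} to $v=|\Rm|$ at scale $r$, with $l=1$. By \eqref{alg} and \eqref{gauss_mono}, for $t\leq4\tau$ we have
$$|\Rm|(x,t)\leq Cm_1r^{-2\ga}t^{\ga-1}+C\eta\,tr^{-4}\leq\big(Cm_1+C\eta L_1^{-4}\big)(4\tau)^{-\ga}t^{\ga-1}.$$
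Here $C$ is independent of $L_1$ and $m_1$. Choose these so that the bracket is at most $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Fix $o\in M$. For $i\in\N$ let $\sigma_i:=\min\{\rho_1,(i-d_M(o,\cdot))_+\}$. The set $\{\sigma_i>0\}$ is relatively compact, so Lemma \ref{restart}, applied to a slightly larger set, gives a short-time flow of bounded curvature on it. This flow is $\eta$-controlled up to time $4^j$ for all sufficiently negative integers $j$. By induction with Lemma \ref{ext}, we obtain a single flow that is defined on $\{\sigma_i>2^jL\}$, and is $\eta$-controlled there up to time $4^j$, for every integer $j$.

Given $x$, choose $j$ with $2^jL<\sigma_i(x)\leq2^{j+1}L$. We see that the flow exists and satisfies \eqref{exist_est}, with $\sigma_i$ in place of $\rho_1$ and with $T:=1/(4L^2)$.

On each compact set we have $\sigma_i=\rho_1$ for large $i$. Our flows have the same smooth initial data and satisfy $|\Rm|\leq1/t$. Hence the local estimates of Chen \cite{Chen} and Shi, in the form of \cite[Lemmata 8.1 and 8.2]{ST}, bound all derivatives of their curvature on compact subsets of $\{t<T\rho_1^2\}$, up to $t=0$ and independently of $i$. A subsequence converges smoothly to the required flow.
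\end{proof}

From now on, $g(t)$ denotes this flow or its lift to $X$. We record the estimates that it satisfies near a point.

\begin{lemma}\label{local}
Suppose $x\in X$ and $\rho_1(x)\geq10$. For $y\in B(x,1/2)$ and $t\in(0,T]$, define
$$E(y,t):=t^{-n/2}\int_{B(x,4)}e^{-d(y,z)^2/(C_1t)}\,d\mu(z),$$
where $C_1=C_1(n,\de)$ is sufficiently large. Then for all $j\geq0$, $l\in\N$ and $s\in(0,1]$,
\begin{gather}
|\nabla^j\Rm|(y,t)\leq Ct^{-j/2}\big(E(y,t)+t^l\big),\label{up}\\
\Kmax\leq\de(t)\Kmin+Ct^l\ \text{ at }(y,t),\qquad\de(t)\geq\max\{\de/2,\de-Ct^\ga\},\label{pinch}\\
cs^n\leq\Vol B(y,s)\leq Cs^n.\label{vol}
\end{gather}
Moreover, if $\vph$ is Lipschitz, $|\vph|\leq1$, and $\vph$ vanishes outside a set $S\subset\subset B(x,1/2)$, then
\begin{equation}\label{mass}
\Big|\int\vph u\,dV_{g(t)}-\int\vph\,d\mu\Big|\leq C\int_0^t\big(s^{-1/2}\Lip\vph+s^{\ga-1}\big)\int_S\big(E(y,s)+s^l\big)\,dV_{g_0}(y)\,ds.
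\end{equation}
\end{lemma}

\begin{proof}
On $B(x,5)$ we have $\rho_1\geq5$, so the flow is $\eta$-controlled there up to time $T$. Lemma \ref{sub} gives \eqref{up} for $j=0$, and Lemma \ref{pers} gives \eqref{pinch}. On $B(y,\sqrt t)\times[t/2,t]$, Shi's estimates bound the geometry at scale $\sqrt t$. We may therefore regard $\heat\Rm=\Rm*\Rm$ as a linear system for $\Rm$. Interior estimates for this system give \eqref{up} for $j\geq1$.

The lower bound in \eqref{vol} holds in any Cartan--Hadamard manifold. For the upper bound, apply Bishop's inequality to $g(Ts^2)$, which is uniformly equivalent to $g_0$ and has curvature at most $Cs^{-2}$.

Finally, $\heat u=-2|\Ric|^2$ and $\partial_t\,dV=u\,dV$. Hence
$$\frac d{dt}\int\vph u\,dV=-\int\langle\nabla\vph,\nabla u\rangle\,dV+\int\vph\,(u^2-2|\Ric|^2)\,dV.$$
Now \eqref{mass} follows from \eqref{up} and the bound $|\Rm|\leq Ct^{\ga-1}$.
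\end{proof}

By \eqref{vol} and \cite{CGT}, the injectivity radius of $g(t)$ at $x\in X$ is at least $c\sqrt t$.

\section{The curvature measure is doubling}\label{doub_sect}

\begin{thm}\label{doub}
There exist $m_2\in(0,m_1]$ and $D<\infty$, depending only on $n$ and $\de$, such that if $F(x,R)\leq m_2$, then
$$F(x,R)\leq D\,\Theta(x,R/4).$$
\end{thm}

\begin{proof}
If not, there are manifolds $X_i$ as above, points $x_i$ and radii $R_i$ such that
\begin{equation}\label{contra}
0<\ep_i:=F(x_i,R_i)\to0\qquad\text{and}\qquad\Theta(x_i,R_i/4)/\ep_i\to0.
\end{equation}
Let $h_i:=R_i-d(x_i,\cdot)$ be the depth in $B(x_i,R_i)$. By Lemma \ref{mono}, the maximum defining $F(x_i,R_i)$ is attained by a ball whose radius is half the depth of its centre $y_i$. Scale so that this radius is $1$. Then
\begin{equation}\label{normal}
h_i(y_i)=2,\qquad\mu_i(B(y_i,1))=\ep_i,\qquad\Theta(z,h_i(z)/2)\leq\ep_i\ \text{ wherever }h_i(z)>0.
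\end{equation}
We may assume that $R_i\to R\in[2,\infty]$. Since $\ep_i\leq m_1$ for large $i$, we have $\rho_1\geq h_i$. Thus Lemma \ref{local} applies around each point $z$ of positive depth, at any scale up to $h_i(z)/10$.

We examine the flows $g_i(t)$ at the times $t_i:=\ep_i$. These times are late enough for the curvature to be small. They are also early enough for the error terms $t_i^l$ to be negligible compared with $\ep_i$.

\medskip\noindent{\bf Claim 1:} After passing to a subsequence, there exist a convex open set $\Omega\subset\R^n$, a point $y\in\Omega$, and embeddings $\Psi_i$ into $X_i$ of an exhaustion of $\Omega$, with $\Psi_i(y)=y_i$, such that $\Psi_i^*g_i(t_i)$ converges to the Euclidean metric in $C^1_{loc}$ and $\Psi_i^*g_i(0)$ does so in $C^0_{loc}$. If $R<\infty$, then $\Omega$ is a ball of radius $R$ centred at the limit of the $x_i$. If $R=\infty$, then $\Omega$ contains a half-space in which $y$ has height $2$, and on which $\lim h_i\circ\Psi_i$ is at least the height.

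\medskip\noindent\emph{Proof of Claim 1:} Fix $a>0$. By \eqref{up}, \eqref{gauss_mono} and \eqref{normal}, on $\{h_i\geq a\}$ we have
$$|\Rm|_{g_i(t_i)}\leq C(a)\big(\ep_it_i^{\ga-1}+t_i\big)\to0.$$
By \eqref{exist_est}, the bi-Lipschitz constant between $g_i(t_i)$ and $g_i(0)$ on this set tends to $1$. Small balls have a lower volume bound, so the injectivity radii are bounded below \cite{CGT}. Local $C^{1,\beta}$ Cheeger--Gromov compactness, followed by a diagonal argument as $a\downarrow0$, gives a flat pointed limit $(\Omega,y)$ of the balls $B(x_i,R_i)$.

The sets $\{h_i\geq a\}$ are convex for $g_i(0)$. So any two points of $\Omega$ are joined by a unique minimising geodesic, which depends continuously on its endpoints. Hence $\Omega$ is simply connected and develops isometrically onto a convex subset of $\R^n$.

The description for $R<\infty$ is now immediate. If $R=\infty$, the geodesics from $y_i$ to $x_i$ subconverge to a ray. The point at distance $s$ along this ray has limiting depth $s+2$, so $\Omega$ contains the ball of radius $s+2$ about it. The union of these balls is the required half-space. The statement about $h_i$ holds because $h_i$ is $1$-Lipschitz. \hfill$//$

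\medskip\noindent{\bf Claim 2:} A subsequence of $W_i:=\ep_i^{-1}\Psi_i^*\Rm_{g_i(t_i)}$ converges weakly to a linearised $\de$-pinched curvature $W$ on $\Omega$. Moreover, $\nu=-\Scal(W)$ is the weak limit of $\ep_i^{-1}\Psi_i^*\mu_i$.

\medskip\noindent\emph{Proof of Claim 2:} Work in a small ball of fixed radius. By \eqref{vol} and \eqref{normal}, the integral of $E(\cdot,s)$ over this ball is $O(\ep_i)$, uniformly for $s\leq t_i$. By \eqref{up} with $l=2$, the tensors $W_i$ are bounded in $L^1_{loc}$, so they subconverge as measures.

The Christoffel symbols of $\Psi_i^*g_i(t_i)$ tend to zero locally uniformly, so the weak form of the Bianchi identity passes to the limit. The pinching passes to the limit by \eqref{pinch}, because $t_i^2/\ep_i\to0$ and $\de(t_i)\to\de$. Finally, for a fixed Lipschitz test function, the right-hand side of \eqref{mass} is $O\big((t_i^{1/2}+t_i^\ga)\ep_i\big)=o(\ep_i)$. \hfill$//$

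\medskip
By \eqref{normal}, $\nu$ has mass at least $1$ on the closed unit ball about $y$. If $R<\infty$, then \eqref{contra} shows that $\nu$ vanishes on a ball of radius $R/4$. This contradicts Lemma \ref{liou}(a). If $R=\infty$, then \eqref{normal} and Lemma \ref{mono} show that $W$ satisfies the hypothesis of Lemma \ref{liou}(b) on the half-space of Claim 1. This is again a contradiction.
\end{proof}

We now fix the function that appears in Theorem \ref{moll}, by setting $\rho:=\rho_{m_2}\leq\rho_1$. Since $\Theta(x,R/2)\leq F(x,R)$ and $F(x,\rho(x))=m_2$, Theorem \ref{doub} gives
\begin{equation}\label{doubling}
\Theta(x,2r)\leq D\,\Theta(x,r)\ \text{ for }r\leq\rho(x)/4,\qquad\text{and}\qquad\Theta(x,\rho(x)/4)\geq m_2/D.
\end{equation}
Define $e(x,t):=\Theta(x,\sqrt t)/t$. Iterating \eqref{doubling} and using Lemma \ref{mono}, we find $N=N(n,\de)\in\N$ such that
\begin{equation}\label{e_bounds}
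c\,(t/\rho^2)^{N}\leq\rho^2e(x,t)\leq C\,(t/\rho^2)^{\ga-1}\qquad\text{for }0<t\leq\rho(x)^2/4.
\end{equation}
The lower bound is polynomial in $t$, whereas the errors in Lemma \ref{local} are smaller than any power of $t$. The next section exploits this gap.

\section{Proof of the Mollification theorem \ref{moll}}\label{moll_sect}

\begin{lemma}[Harnack estimate for the curvature]\label{harnack}
There exists $\theta_0=\theta_0(n,\de)\in(0,T/4]$ such that for $0<t\leq\theta_0\rho(x)^2$ we have, at $(x,t)$,
$$u\geq ce,\qquad|\nabla^j\Rm|\leq Ct^{-j/2}e,\qquad\Kmax\leq\big(\de-C(t/\rho^2)^\ga\big)\Kmin.$$
\end{lemma}

\begin{proof}
Scale so that $\rho(x)=10$, and write $e=e(x,t)$. Apply Lemma \ref{local} with $l=N+1$. By \eqref{e_bounds},
\begin{equation}\label{absorb}
t^l\leq Cte\qquad\text{and}\qquad te\leq Ct^\ga.
\end{equation}
By \eqref{doubling}, for every $a>0$ we have
\begin{equation}\label{tail}
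\int_{B(x,4)}\exp\Big(-\frac{d(x,z)^2}{at}\Big)\,d\mu(z)\leq C(a)\,\mu(B(x,\sqrt t))=C(a)\,t^{n/2}e.
\end{equation}
Hence, for each $\kappa\in(0,1/2)$, estimate \eqref{up} gives
\begin{equation}\label{upP}
|\nabla^j\Rm|\leq C(\kappa)\,t^{-j/2}e\qquad\text{on }P:=B(x,2\sqrt t)\times[\kappa t/2,t].
\end{equation}
This contains the second assertion of the lemma.

To prove the first, choose a cutoff $0\leq\vph\leq1$ that equals $1$ on $B(x,\sqrt t/2)$, vanishes outside $S:=B(x,\sqrt t)$, and has $\Lip\vph\leq2/\sqrt t$. For $s\leq t$, \eqref{vol} gives
$$\int_Ss^{-n/2}\exp\Big(-\frac{d(y,z)^2}{C_1s}\Big)\,dV_{g_0}(y)\leq C\exp\Big(-\frac{d(x,z)^2}{8C_1t}\Big).$$
With \eqref{tail} and \eqref{absorb}, this shows that $\int_S(E(\cdot,s)+s^l)\leq C\mu(S)$. Therefore \eqref{mass} gives
$$\Big|\int\vph u\,dV_{g(\kappa t)}-\int\vph\,d\mu\Big|\leq C(\kappa^{1/2}+\kappa^\ga)\,\mu(S).$$
By \eqref{doubling}, $\int\vph\,d\mu\geq c\mu(S)$. We can thus fix $\kappa=\kappa(n,\de)$ so that $\int\vph u\,dV_{g(\kappa t)}\geq ct^{n/2}e$. It follows that $u(\cdot,\kappa t)\geq ce$ at some point of $S$. By \eqref{upP}, such a bound then holds on a ball of radius $c\sqrt t$ about that point.

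By \eqref{pinch} and \eqref{absorb}, we have $u\geq-Cte$ on $P$. Also $(\partial_s-\Delta)u=-2|\Ric|^2\geq-Ce^2$ there. So
$$w(\cdot,s):=u(\cdot,s)+Cte+Ce^2s$$
is a nonnegative supersolution of the heat equation on $P$, and $0\leq w-u\leq Ct^\ga e$. After rescaling by $t$, the flow has uniformly bounded geometry on $P$. The weak parabolic Harnack inequality therefore gives $w(x,t)\geq ce$. If $\theta_0$ is small, we conclude that $u(x,t)\geq ce/2$.

In particular $\Kmin\leq-ce$ at $(x,t)$. The error term in \eqref{pinch} is then at most $-Ct\Kmin$, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moll}]
Let $\theta\in(0,\theta_0/8)$ be small, to be chosen depending on $n$, $\de$ and $\ep$. Until the last paragraph of the proof, constants are independent of $\theta$. We will evaluate the flow at a time close to $\theta\rho(x)^2$, and we begin by making this time a smooth function of $x$.

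For $t/(\theta\rho(x)^2)\in[1/2,2]$, define
$$Y(x,t):=\int_X\theta\rho(y)^2\,\psi_t(x,y)\,dV_{g(t)}(y).$$
Here $\psi_t(x,\cdot)$ is a fixed smooth bump function of $d_{g(t)}(x,\cdot)^2/t$, normalised to have integral $1$. We take it to be supported within distance $c\sqrt t$ of $x$, well inside the injectivity radius. The flow has bounded geometry at scale $\sqrt t$. Since $\rho$ is Lipschitz, $\theta\rho^2$ oscillates by at most $C\sqrt\theta\,t$ on the support of $\psi_t(x,\cdot)$. Consequently
$$|Y-\theta\rho^2|\leq C\sqrt\theta\,t\qquad\text{and}\qquad|\nabla^i\partial_t^jY|\leq C\sqrt\theta\,t^{1-j-i/2}\quad\text{for }i+j\geq1.$$
For small $\theta$, the equation $t=Y(x,t)$ has a unique solution $t=\tau(x)$ in this range. The function $\tau$ is smooth and descends to $M$. With derivatives at $x$ taken with respect to the fixed metric $g(\tau(x))$, it satisfies
\begin{equation}\label{tau}
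|\nabla^i\tau|\leq C\sqrt\theta\,\tau^{1-i/2}\qquad\text{for }i\geq1.
\end{equation}

Define $g$ by $g_x:=g(\tau(x))_x$. By \eqref{exist_est}, we have $e^{-C\theta^\ga}g_0\leq g\leq e^{C\theta^\ga}g_0$.

To compute the curvature of $g$ at a point $x_0$, write $t_0:=\tau(x_0)$ and $e_0:=e(x_0,t_0)$. Near $x_0$ we have $g=g(t_0)+h$, where
$$h_x=-2\int_{t_0}^{\tau(x)}\Ric(x,s)\,ds.$$
Lemma \ref{harnack} and the evolution equation of the curvature give $|\nabla^i\partial_t^j\Ric|\leq Ct_0^{-j-i/2}e_0$ at $(x_0,t_0)$. By \eqref{tau} and the chain rule,
$$h(x_0)=0\qquad\text{and}\qquad|\nabla^ih|(x_0)\leq C\sqrt\theta\,e_0\,t_0^{1-i/2}\quad\text{for }i\geq1.$$
Since $t_0e_0\leq C$, it follows that at $x_0$,
$$|\Rm_g-\Rm_{g(t_0)}|\leq C(|\nabla^2h|+|\nabla h|^2)\leq C\sqrt\theta\,e_0\qquad\text{and}\qquad|\nabla^j\Rm|_g\leq Ct_0^{-j/2}e_0.$$
By Lemma \ref{harnack}, for small $\theta$ the metric $g$ satisfies $\Kmax\leq-ce_0$ and is $(\de-C\theta^\ga)$-pinched at $x_0$.

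Now fix $\theta$ small enough in terms of $\ep$. Then $t_0$ is comparable to $\rho(x_0)^2$, and by \eqref{e_bounds}, $e_0$ is comparable to $\rho(x_0)^{-2}$. This gives \eqref{moll_est}.
\end{proof}

\section{Proof of the hyperbolicity Theorem \ref{hyp}}

In this section constants may also depend on $\ep$. By \eqref{moll_est}, $\hat g$ is uniformly equivalent to $\rho^{-2}g_0$. It is complete because $\rho$ is Lipschitz. Estimate \eqref{moll_est} also gives $|\nabla^j\log(-\Scal_g)|_g\leq C\rho^{-j}$ for $j\geq1$. The curvature bounds for $\hat g$ then follow from the formula for a conformal change. As $(X,g)$ is a Cartan--Hadamard manifold, its balls have at least Euclidean volume. So small $\hat g$-balls in $X$ have a uniform lower volume bound, and \cite{CGT} bounds the injectivity radius.

It remains to prove hyperbolicity. We write $\hat d$ for the distance of $\hat g$ on $X$.

\medskip\noindent{\bf Claim:} Each side of a $g$-geodesic triangle in $X$ lies within $\hat d$-distance $C$ of the union of the other two.

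\medskip\noindent\emph{Proof of Claim:} We may assume that the vertices do not lie on one geodesic. Let $\Sigma$ be the ruled surface formed by the $g$-geodesics from one vertex to the opposite side $\sigma$, with the metric induced by $g$. It is a disc with three geodesic sides, and is smooth away from that vertex. Since $\Sigma$ is ruled, its Gauss curvature satisfies $K_\Sigma\leq\Kmax(g)\leq-c\rho^{-2}$. By Gauss--Bonnet,
\begin{equation}\label{GB}
c\int_\Sigma\rho^{-2}\,dA\leq\pi.
\end{equation}
Suppose $p\in\sigma$ has $\hat d$-distance greater than $J+1$ from the other two sides, where $J\in\N$. Choose $p_1,\dots,p_J\in\sigma$ with $\hat d(p,p_i)=i$. For a small constant $c'$, the ambient balls $B_g(p_i,c'\rho(p_i))$ are disjoint and miss the other two sides. Since $\Sigma$ is simply connected with $K_\Sigma\leq0$, its intrinsic half-disc of radius $c'\rho(p_i)$ about $p_i$ has at least Euclidean area. Each half-disc therefore contributes at least a fixed amount to the left-hand side of \eqref{GB}. Hence $J\leq C$. \hfill$//$

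\medskip
We finish with the criterion of Masur--Schleimer and Bowditch \cite[Proposition 3.1]{Bow}. Suppose that in a geodesic space each pair of points $x,y$ is joined by a path $\mathcal L(x,y)$. Suppose further that $\mathcal L(x,y)$ has diameter at most $h$ when $d(x,y)\leq1$, and that it always lies within distance $h$ of $\mathcal L(x,z)\cup\mathcal L(z,y)$. Then the space is hyperbolic, with a constant depending only on $h$. (The criterion is stated in \cite{Bow} for graphs, and the general case follows by passing to a net.)

Take $\mathcal L(x,y)$ to be the $g$-geodesic. The second condition is the Claim. If $\hat d(x,y)$ is less than a small constant, then $\mathcal L(x,y)$ lies in $B(x,\rho(x)/2)$, which has bounded $\hat d$-diameter. So the first condition holds after $\hat d$ is multiplied by a constant. This proves Theorem \ref{hyp}. \hfill$\Box$

\section{Proof of the pointwise Gromov--Thurston theorem}\label{GT_sect}

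In this section, a \emph{good action} is the action by deck transformations of a torsion-free word hyperbolic group $\Gamma=\pi_1(M)$ on $(X,\hat g)$, where $\hat g$ is given by Theorem \ref{hyp} for fixed $n$, $\de$ and $\ep=\de/2$.

The Margulis lemma \cite{KW} gives $\ep_0=\ep_0(n,\de)>0$ such that, for each $x\in X$, the elements moving $x$ by less than $\ep_0$ generate a virtually nilpotent group $\Gamma_x$. In a torsion-free hyperbolic group, a subgroup that contains no free group of rank two is cyclic or trivial. So $\Gamma_x$ is cyclic or trivial.

\begin{lemma}\label{segment}
For each $D_1>0$ there exists $D_2=D_2(n,\de,D_1)$ with the following property. In a good action, suppose that $a,b\in\Gamma$ generate a free group of rank two, and that each moves both $x$ and $y$ by at most $D_1$. Then $\hat d(x,y)\leq D_2$.
\end{lemma}

\begin{proof}
Let $q\in\N$, and suppose that $\hat d(x,y)>4qD_1+C\Delta_0$ for a large universal $C$. Let $z$ be the midpoint of a geodesic $[x,y]$. A word $w$ of length at most $q$ in $a$ and $b$ moves $x$ and $y$ by at most $qD_1$. By hyperbolicity, $wz$ lies within $C\Delta_0$ of $[x,y]$ and within $qD_1+C\Delta_0$ of $z$. By volume comparison, the points $wz$ can be covered by $C(qD_1+1)$ balls of radius $\ep_0/3$.

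If $wz$ and $w'z$ lie in the same ball, then $w^{-1}w'\in\Gamma_z$. A cyclic subgroup of a free group contains at most $4q+1$ elements of length at most $2q$. Counting reduced words, we obtain $3^q\leq C(qD_1+1)(4q+1)$. This is false for large $q$.
\end{proof}

The next lemma is an application of the method of Bestvina \cite{Bes}, Paulin \cite{Pau} and Rips. Belegradek \cite{Be} used this method in a similar way under global pinching.

\begin{lemma}\label{rips}
Let $\mathcal A$ be the fundamental group of a closed hyperbolic manifold of dimension at least three, with a finite generating set $\mathcal S$. There exists $D_1=D_1(n,\de,\mathcal A,\mathcal S)$ such that, for every good action and every injective homomorphism $\iota:\mathcal A\to\Gamma$, some point of $X$ is moved by at most $D_1$ by each element of $\iota(\mathcal S)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such actions for which
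$$\lambda_i:=\inf_x\max_{s\in\mathcal S}\hat d(x,\iota_i(s)x)\to\infty.$$
The spaces are uniformly hyperbolic. After dividing distances by $\lambda_i$, the Bestvina--Paulin construction gives a limiting action of $\mathcal A$ on a real tree with no global fixed point.

Suppose that the pointwise stabiliser of a nondegenerate arc contains a free group $\langle a,b\rangle$ of rank two. The arc is a limit of segments of length comparable to $\lambda_i$, whose endpoints are moved a distance $o(\lambda_i)$ by $a$ and $b$. On the middle halves of these segments, $a$, $b$ and $b^2$ act as translations up to an error $C\Delta_0$. The commutators $[a,b]$ and $[a,b^2]$ therefore move every point of the middle thirds by at most $C\Delta_0$; see \cite{Pau}. They generate a free group of rank two, which contradicts Lemma \ref{segment}.

Thus arc stabilisers are cyclic or trivial. Ascending chains of cyclic subgroups of $\mathcal A$ terminate, so the action is stable. By \cite[Theorem 9.5]{BF}, $\mathcal A$ splits nontrivially over a cyclic or trivial group. This is impossible for the fundamental group of a closed aspherical manifold of dimension at least three.
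\end{proof}

\begin{proof}[Proof of Corollary \ref{GTcor}]
We recall the construction of \cite{GT}. For each $n\geq4$, there is a closed oriented hyperbolic $n$-manifold containing a compact, connected, two-sided, totally geodesic hypersurface $Q$ with nonempty totally geodesic boundary $V$. Cut the manifold along $Q$, and glue $k$ copies cyclically. The result is a $k$-fold cover $N_k$ branched along $V$. Its hyperbolic cone metric, with angle $2\pi k$ along $V$, is locally $\mathrm{CAT}(-1)$ and can be smoothed to a metric of negative curvature. In particular $\Gamma_k:=\pi_1(N_k)$ is torsion-free hyperbolic. We show that for fixed $\de$, only finitely many $N_k$ carry pointwise $\de$-pinched metrics.

The manifold $N_k$ contains $k$ copies $Q_1,\dots,Q_k$ of $Q$, which meet along $V$ at angles of at least $2\pi$. For $i\neq j$, the union $Q_i\cup Q_j$ is therefore locally convex. It is a copy of the double of $Q$, which is a closed hyperbolic $(n-1)$-manifold. Choose a base point in a component $V_0$ of $V$, and let $\mathcal A$ be the fundamental group of the double. We obtain injections $\iota_{ij}:\mathcal A\to\Gamma_k$ that all agree on $\pi_1(V_0)$. For $s\in\pi_1(Q)$, write $s_\pm\in\mathcal A$ for its images in the two halves of the double, and $s_i\in\Gamma_k$ for its image in $Q_i$. Thus $\iota_{ij}(s_+)=s_i$ and $\iota_{ij}(s_-)=s_j$.

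\medskip\noindent{\bf Claim:} There exist $s,s'\in\pi_1(Q)$ such that $s_+^{-1}s_-$ and $(s'_+)^{-1}s'_-$ do not commute.

\medskip\noindent\emph{Proof of Claim:} The universal cover $\tilde Q$ is a convex subset of $\mathbb H^{n-1}$ bounded by disjoint hyperplanes. Let $\tilde V$ be the one stabilised by $\pi_1(V_0)$. This group has infinite index in $\pi_1(Q)$, so we can choose $s$ and $s'$ such that $\tilde V$, $s^{-1}\tilde V$ and $(s')^{-1}\tilde V$ are distinct. If $\mathfrak r$ is the reflection in $\tilde V$, then $s_-=\mathfrak rs_+\mathfrak r$. Hence $s_+^{-1}s_-$ is the product of the reflections in $s^{-1}\tilde V$ and $\tilde V$. Its axis is their common perpendicular, which meets $\tilde Q$ in a segment joining these two hyperplanes. The same holds for $s'$. The two axes are different, so the two elements do not commute. \hfill$//$

\medskip
Since $\dim V_0\geq2$, we can choose $b,b'\in\pi_1(V_0)$ that generate a free group of rank two. Fix a finite generating set $\mathcal S$ of $\mathcal A$ containing $b$, $b'$, $s_+$ and $s'_+$.

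Suppose that $N_k$ has a pointwise $\de$-pinched metric. This metric is not flat, so Theorem \ref{hyp} gives a good action of $\Gamma_k$. Apply Lemma \ref{rips} to $\iota_{i,i+1}$, with indices modulo $k$. We obtain points $x_i\in X$ that are moved by at most $D_1$ by each of $b$, $b'$, $s_i$ and $s'_i$. By Lemma \ref{segment}, $\hat d(x_i,x_1)\leq D_2$. Thus all the points $s_ix_1$ and $s'_ix_1$ lie within distance $D_1+2D_2$ of $x_1$.

The ball of this radius can be covered by a number of balls of radius $\ep_0/3$ that is bounded independently of $k$. If $k$ is large, there exist $i\neq j$ with
$$\hat d(s_ix_1,s_jx_1)<\ep_0\qquad\text{and}\qquad\hat d(s'_ix_1,s'_jx_1)<\ep_0.$$
Then $s_i^{-1}s_j$ and $(s'_i)^{-1}s'_j$ lie in the abelian group $\Gamma_{x_1}$. Since $\iota_{ij}$ is injective, this contradicts the Claim.
\end{proof}

\begin{rmk}
The argument used only the fundamental group. For large $k$, no complete pointwise $\de$-pinched $n$-manifold has fundamental group $\Gamma_k$.
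\end{rmk}

\section{Proof of Theorem \ref{near1}}

A pointwise $\de$-pinched metric with $\de\geq1/2$ is also pointwise $1/2$-pinched. We carry out all the constructions above with the constants for pinching $1/2$. We fix $\theta$ in Section \ref{moll_sect} so small that $g$ is $(1+\ep)$-bi-Lipschitz to $g_0$. It then suffices to prove the following. If $X_i$ are the universal covers of non-flat, complete, pointwise $\de_i$-pinched manifolds with $\de_i\to1$, and $x_i\in X_i$, then the sectional curvatures of $\hat g_i$ at $x_i$ tend to $-1$ along a subsequence.

Scale so that $\rho_i(x_i)=1$, where $\rho_i$ now denotes the function $\rho$ on $X_i$. By Theorem \ref{hyp}, $(X_i,\hat g_i,x_i)$ subconverges smoothly to a complete manifold $X_\infty$. The functions $\log\rho_i$ are uniformly Lipschitz for $\hat g_i$, so $\rho_i$ subconverges locally uniformly to some $\rho_\infty>0$. By \eqref{exist_est} and Shi's estimates, the flows subconverge smoothly to a flow $g_\infty(t)$ on $\{0<t<T\rho_\infty^2\}$. Since \eqref{exist_est} is integrable in time, the initial metrics converge locally uniformly to a continuous metric $g_\infty(0)=\lim_{t\downarrow0}g_\infty(t)$.

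Let $Z$ be the curvature tensor minus its constant curvature part. The reaction term in the evolution equation of $Z$ is quadratic in the curvature and vanishes when $Z=0$. Hence $\heat|Z|\leq C|\Rm||Z|$. Initially $|Z|\leq o(1)\,u$ as $i\to\infty$. Applying Lemma \ref{sub} at scale $r$ and passing to the limit, we find that
\begin{equation}\label{Z}
|Z|(x,t)\leq C_l\,r^{-2}(t/r^2)^l\qquad\text{for }t\leq\tau.
\end{equation}
This holds whenever $\tau\leq r^2$ and, for all large $i$, the approximating flows are $\eta$-controlled up to time $\tau$ on the balls of radius $5r$ about the points corresponding to $x$.

In particular $Z$ vanishes to infinite order as $t\downarrow0$, locally uniformly. By interpolation with Shi's estimates, so do its spatial derivatives. By the contracted Bianchi identity, so do $\nabla u$ and $\Delta u$. Thus $|\partial_tu|\leq Ct^{\ga-1}|u|+Ct$ locally, and $u$ converges locally uniformly to a finite constant $a$ as $t\downarrow0$. By \eqref{mass}, the measures $\mu_i$ converge weakly to $a\,dV_{g_\infty(0)}$.

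Now \eqref{doubling} and \eqref{vol} give $a\rho_\infty^2\geq c$. So $a>0$, and $\rho_\infty$ has a positive lower bound. It follows that $g_\infty(0)$ is complete. It also follows that there is one $\tau>0$ for which \eqref{Z} holds for all large $r$. Letting $r\to\infty$, we find that $Z=0$ for $0<t\leq\tau$. By Schur's theorem, the flow has constant curvature at these times. As a limit of Cartan--Hadamard manifolds, $X_\infty$ is simply connected, so $g_\infty(0)$ is a scaled hyperbolic space.

The functions $F$ on $X_i$ converge to the corresponding function of this hyperbolic space. Indeed, balls of small radius contribute little, by Lemma \ref{mono}, and the values of $\Theta$ on the remaining balls converge uniformly. The limit function is independent of the centre and strictly increasing in the radius. Hence $\rho_\infty\equiv1$.

We may now take $\tau=T/2$ in \eqref{Z}, so $g_\infty(t)$ has constant negative curvature up to time $T/2$. Since $\rho_i\to1$, the time functions constructed in Section \ref{moll_sect} converge smoothly to the constant $\theta$. The mollified metrics therefore converge smoothly to $g_\infty(\theta)$, and $\hat g_i$ converges smoothly to a metric of constant curvature $-1$. \hfill$\Box$

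\section{Bounded harmonic functions}

In this section we prove Corollary \ref{harm}. Once the metric has been mollified, we can follow the method of Cheng \cite{Cheng} and V\"ah\"akangas \cite{Va}. Constants may now depend on the manifold.

\begin{proof}
Suppose $g_0$ is not flat. Let $g$ be given by Theorem \ref{moll} with $\ep=\de/2$. We use polar coordinates $(r,\omega)$ for $g$ about a point $o$. Since $\rho$ is Lipschitz, $\Kmax(g)\leq-c(1+r)^{-2}$.

Along each ray, let $j$ and $J$ solve $j''=-\Kmax j$ and $J''=-\Kmin J$, with value $0$ and derivative $1$ at $r=0$. By comparison, for $r\geq1$ we have $j\geq cr^{\beta}$ for some $\beta>1$. Let $\sigma:=2/\de$. The pinching of $g$ shows that $\sigma j'/j$ is a supersolution of the Riccati equation satisfied by $J'/J$. Hence $J\leq Cj^\sigma$ for $r\geq1$.

Given $f\in C^\infty(S^{n-1})$, let $\phi$ be a smooth function on $M$ that equals $f(\omega)$ for $r\geq1$. By Rauch's theorem, $|\nabla\phi|\leq C/j$ for $r\geq1$. The volume element is at most $J^{n-1}\,dr\,d\omega$. We can therefore fix $q>2$, independent of $f$, so large that
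$$I:=\int_Mr^{q-2}|\nabla\phi|^q\,dV_g<\infty.$$

Let $h_R$ be the $g_0$-harmonic function on $\{r<R\}$ with boundary values $\phi$, and set $w:=h_R-\phi$. Test the equation with $|w|^{q-2}w$. Since $g$ and $g_0$ are uniformly equivalent, we obtain
$$\int|w|^{q-2}|\nabla w|^2\leq C\int|w|^{q-2}|\nabla\phi|^2.$$
Hardy's inequality $\int r^{-2}v^2\leq C\int|\nabla v|^2$ holds on $(M,g)$, because $\Delta r\geq(n-1)/r$ and $n\geq3$. Apply it to $v=|w|^{q/2}$, and use H\"older's inequality. This gives $\int r^{-2}|w|^q\leq CI$, with $C$ independent of $R$.

Along a sequence $R\to\infty$, the functions $h_R$ converge to a bounded $g_0$-harmonic function $h$ with
$$\int_Mr^{-2}|h-\phi|^q\,dV_g<\infty.$$
On the other hand, $dV_g\geq r^{n-1}\,dr\,d\omega$, so $\int r^{-2}|\phi|^q\,dV_g=\infty$ unless $f=0$. Thus linearly independent functions $f$ give linearly independent functions $h$.
\end{proof}

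\end{document}
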